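# Density fluctuations in the exact ground state of the electron gas: Perimeter law and hyperuniformity exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hyperuniform many-body systems have anomalously small density fluctuations at long wavelengths. Within the random-phase and Hubbard approximations, the structure factor of the $d$-dimensional electron liquid scales as $S(k)\sim k^\alpha$ with $\alpha=(d+1)/2$. We study the exact ground states in two and three dimensions, with no assumption of weak coupling, clustering, or Fermi-liquid behavior. For every Zeeman energy and almost every density, we prove that the weight of the structure factor in $|k|<K$ is at most $CK^{2d-1}|\ln K|^5$. In two dimensions, the number variance in a disk of radius $R$ therefore lies between $cR$ and $CR\ln^6R$, and $1\le\alpha\le3/2$. In three dimensions, $\alpha=2$ exactly. The proof rests on showing that large-scale fluctuations of the stress cost more energy than a ground state has available.

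## I. INTRODUCTION

Long-wavelength density fluctuations distinguish many states of matter. A homogeneous system is hyperuniform if the variance $\mathrm{Var}(R)$ of the particle number in a ball grows more slowly than its volume [1]. If $S(k)\sim\mathcal Bk^\alpha$, this variance scales as $R^{d-1}$ for $\alpha>1$ (class I), as $R^{d-1}\ln R$ for $\alpha=1$ (class II), and as $R^{d-\alpha}$ for $0<\alpha<1$ (class III).

Wang, Samajdar, and Torquato [2] examined interacting electrons from this viewpoint. They obtained $\alpha=3/2$ in two dimensions and $\alpha=2$ in three, using the random-phase approximation (RPA) and the Hubbard approximation. Neither scheme has an error bound at a fixed interaction parameter $r_s$. Their general argument for hyperuniformity, from the fluctuation-compressibility relation, interchanges the limits $T\to0$ and $k\to0$ and gives no rate.

Exact quantum results are more limited. Screening sum rules have been derived under clustering assumptions [3]. Frequency sum rules locate the plasmon [4,5], but they do not exclude spectral weight near zero frequency, which could dominate $S(k)$. The upper bounds of Ref. [6] require an energy gap.

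More is known for classical gases. Leblé proved hyperuniformity of the planar logarithmic gas [7]. For the three-dimensional Coulomb gas, Serfaty bounded the variance of smooth statistics at scale $R$ by $O(R^2)$, which corresponds to $\alpha\ge1$ [8]; see also Ref. [9]. Lachièze-Rey deduced $\mathrm{Var}(R)=O(R^2\ln R)$ for stationary limit points [10]. Peilen and Serfaty obtained local laws and fluctuation bounds for Riesz gases, including the planar $1/r$ gas [11].

In this work, we prove that the exact two-dimensional electron gas obeys the perimeter law up to logarithms, and that the three-dimensional gas has $\alpha=2$. Both statements hold at almost every $r_s$, whatever the phase. We know of no earlier proof of either.

Several tools come from earlier work. Particle relocation was used to control classical Coulomb potentials by Cohen and Hernández [9] and by Thoma [12], and weighted removal inequalities go back to Benguria and Lieb [13]. Combining particle transport with energy comparisons is the strategy of Refs. [8,14]; Ref. [8] also assumes regularity of the free energy for its conditional central limit theorem. We use Fock-space localization [15] and the IMS localization formula [16] as well. The main new step is a local stress inequality, valid for every wavefunction, which we apply with a strain that depends on the fluctuating potential.

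Section II gives the definitions, Sec. III the results, and Sec. IV their limitations. The proofs are in Appendices A–C.

## II. DEFINITIONS AND PRELIMINARIES

### A. The electron gas

We use atomic units and take $d\in\{2,3\}$. The interaction $V(x)=1/|x|$ has Fourier transform $v(k)=2\pi/|k|$ or $4\pi/|k|^2$. On a cubic torus of side $L$, put $V_L(x)=L^{-d}\sum_{k\ne0}v(k)e^{ik\cdot x}$. On the centered cube, $V_L-V$ is $L^{-1}$ times a fixed smooth function of $x/L$. The Hamiltonian is

$$
H=\sum_{j=1}^N\left(-\tfrac12\Delta_j-h\sigma_j\right)+\sum_{i<j}V_L(x_i-x_j),\qquad \sigma_j=\pm1. \tag{1}
$$

The Zeeman energy $h\in\mathbb R$ is fixed and controls the polarization. All results also hold for spinless, i.e., fully polarized, electrons.

Let $E(N,L)$ be the fermionic ground-state energy, and let

$$
e(\rho)=\limsup_{N\to\infty}E(N,L)/N,\qquad N/L^d=\rho .
$$

We call $\rho$ **regular** if $e$ is differentiable there and, for $\rho'$ near $\rho$,

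$$
e(\rho')\ge e(\rho)+e'(\rho)(\rho'-\rho)-C(\rho'-\rho)^2. \tag{2}
$$

Appendix A shows that almost every density is regular.

### B. Pair statistics

Choose any ground state for each $N$, and define

$$
S_N(k)=\frac1N\Big\langle\Big|\sum_je^{ik\cdot x_j}\Big|^2\Big\rangle,\qquad
\mathcal S_N=\Big(\frac{2\pi}L\Big)^d\sum_{k\ne0}S_N(k)\,\delta_k .
$$

These measures are uniformly bounded on unit balls (Appendix A). We write $\mathcal S$ for any subsequential vague limit at fixed $\rho$. Working with measures allows for Bragg peaks. The limiting number variance and the integrated structure factor are

$$
\mathrm{Var}(R)=\rho\int\frac{R^d}{|k|^d}J_{d/2}^2(|k|R)\,\mathcal S(dk),\qquad Z(K)=\mathcal S(\{|k|<K\}). \tag{3}
$$

The exponent $\alpha$ is defined by $Z(K)=K^{d+\alpha+o(1)}$. Inequalities for $\alpha$ refer to all limit points of $\ln Z/\ln K-d$. The plasma frequency is $\omega_p(k)=\sqrt{\rho v(k)k^2}$.

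## III. HYPERUNIFORMITY OF INTERACTING ELECTRONS

### A. Structure factor

**Theorem.** *Let $d\in\{2,3\}$, $h\in\mathbb R$, and $\rho>0$. There is a constant $C=C(d,h,\rho)$ such that every limit $\mathcal S$ has the following properties.*

*(a) On $|k|<1$,*
$$
\mathcal S(dk)\ge\frac{k^2}{2\sqrt{\omega_p(k)^2+Ck^2}}\,dk .
$$

*(b)* $\displaystyle\int_{|k|<1}|k|^{2-2d}\,\mathcal S(dk)\le C$.

*(c) If $\rho$ is regular, and hence for almost every $\rho$,*
$$
Z(K)\le CK^{2d-1}|\ln K|^5,\qquad 0<K\le\tfrac12 . \tag{4}
$$

Part (c) is the main result, and part (b) is a step toward it. Part (a) is a rigorous version of the familiar third-moment argument [4]. Its leading term is the RPA expression of Ref. [2].

### B. Exponents and number variance

**Corollary.** *At every regular density, for large $R$ and small $K$,*

$$
d=2:\qquad cR\le\mathrm{Var}(R)\le CR\ln^6R,\qquad 1\le\alpha\le\tfrac32 ;
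$$
$$
d=3:\qquad cK^5\le Z(K)\le CK^5|\ln K|^5,\qquad \alpha=2 .
$$

*Proof.* The statements about $Z$ and $\alpha$ follow from (a) and (c). The kernel in Eq. (3) is at most $C\min(R^{2d},R^{d-1}|k|^{-d-1})$. For $d=2$, Eq. (4) bounds the contribution of $|k|<1/R$, and of each of the $O(\ln R)$ dyadic shells up to $|k|=1$, by $CR\ln^5R$. The region $|k|>1$ contributes $O(R)$. The lower bound follows from (a) on $1/2<|k|<1$ and the large-argument form of the Bessel function. ∎

The same kernel bound, part (b), and dominated convergence give the middle column of Table I.

**Table I.** Approximate and exact long-wavelength behavior.

| System | RPA and Hubbard [2] | Exact, every density | Exact, regular densities |
|---|---|---|---|
| 2D | $\alpha=3/2$ | $\mathrm{Var}(R)=o(R^2)$ | $\mathrm{Var}(R)=R^{1+o(1)}$ |
| 3D | $\alpha=2$ | $\mathrm{Var}(R)=O(R^2)$ | $\alpha=2$ |

### C. Origin of the bound

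A cube of side $\ell$ can be cut out of any state, strained by an amount $t$, and used to tile space. Its strained energy density is therefore at least the bulk value, up to a surface error of order $\ell^{-1}\ln\ell$. In a ground state, the unstrained energy density attains this bound on average. Expanding in $t$ and using Eq. (2) bounds the squared deviation of the cube's stress from the bulk pressure by roughly $1/\ell$.

Force balance transfers this estimate to the electrostatic potential at scale $\ell$. The variance of that potential is of order $\ell^{2d-2}$ times the weight of $\mathcal S$ at $|k|\sim1/\ell$, which gives Eq. (4).

## IV. DISCUSSION AND CONCLUSIONS

At almost every interaction strength, the exact ground state has the RPA exponent of $S(k)$ in three dimensions and the RPA growth exponent of the number variance in two.

Several questions remain open. We have not proved $\alpha=3/2$, or strict class I behavior, in two dimensions. There the plasmon contribution to the potential variance is $\ell^{-3/2}$, which is below the accuracy of a surface-order comparison. The RPA coefficient $\mathcal B$ is obtained only as a lower bound. We also make no claim about individual spin components, so the multihyperuniformity found in Ref. [2] remains unproved for exact ground states.

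Quantum wires are not treated here. We note, however, that the law $S(k)\propto k/\sqrt{|\ln k|}$ of Ref. [2] gives $\mathrm{Var}(R)\asymp\sqrt{\ln R}$ in Eq. (3). This variance is unbounded, so that law lies between classes I and II.

## APPENDIX A: MOMENTS OF THE POTENTIAL

### 1. Conventions

We translate the ground state $\psi$ by a uniformly random vector and rotate it, together with its torus, by a uniformly random rotation. The symbol $\mathbb E$ averages over these operations and over $|\psi|^2$, and $\|\cdot\|_q$ is the corresponding norm. We regard

$$
n=\sum_j\delta_{x_j},\qquad\nu=n-\rho,\qquad\phi(x)=\sum_jV_L(x-x_j)
$$

as periodic on $\mathbb R^d$. They are stationary and isotropic, and $\mathbb E|\nu(f)|^2=\rho(2\pi)^{-d}\int|\hat f|^2d\bar{\mathcal S}_N$, where the bar denotes the rotational average. The side $L$ is large. Constants never depend on $L$ or on the scales and moment orders introduced below.

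Fix a smooth radial probability density $\xi$ supported in the unit ball, and the Poisson kernel $P=c_d(1+|x|^2)^{-(d+1)/2}$. Write $\xi_s=s^{-d}\xi(\cdot/s)$, and likewise $P_s$. Put

$$
\Theta=1+P*|\phi| .
$$

For every real Lipschitz function $W$ of the positions, symmetric or not, the Schrödinger equation gives

$$
\langle W\psi,(H-E)W\psi\rangle=\tfrac12\langle|\nabla W|^2\rangle. \tag{A1}
$$

Next, $(-\Delta)^{(d-1)/2}\phi$ is a positive multiple of $\nu$. The gradient and difference formulas for these operators show that $\int G(f)(-\Delta)^{(d-1)/2}f\ge0$ for nondecreasing $G$. Hence, for a Lipschitz probability density $\zeta$ such as $\xi$ or the kernel $\eta$ below,

$$
\mathbb E\big[(\zeta*n)\,G(\zeta*\phi)\big]\ge\rho\,\mathbb E\,G(\zeta*\phi). \tag{A2}
$$

The inequality is reversed for nonincreasing $G$. Fields written without an argument are evaluated at the origin.

For a fixed $\lambda>0$ and $r=|x|$, define

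$$
\begin{aligned}
d=2:&\quad \eta=P_\lambda, &&\eta*V=(r^2+\lambda^2)^{-1/2},\\
d=3:&\quad \eta=e^{-r/\lambda}/(8\pi\lambda^3), &&\eta*V=V-e^{-r/\lambda}\big(r^{-1}+(2\lambda)^{-1}\big).
\end{aligned}
$$

Write $\phi_\eta=\eta*\phi$ and $n_\eta=\eta*n$. The function $V^{\rm sr}=V-\eta*V$ is positive and integrable, and $V_L-\eta*V_L$ is its periodization minus its mean. Moreover, $\eta*V_L$ is bounded and positive definite. Therefore

$$
\phi\ge\phi_\eta-C\rho,\qquad\sum_{j\ge2}V_L(x_1-x_j)\ge\phi_\eta(x_1)-C(1+\rho), \tag{A3}
$$
$$
\sum_{i<j}V_L(x_i-x_j)\ge\sum_{i<j}V^{\rm sr}(x_i-x_j)-CN(1+\rho). \tag{A4}
$$

We also have $|(-\Delta)^{(d-1)/2}P|+|\nabla\eta|\le CP$, and $|\nabla\eta*V_L(x)|\le C(1+|x|)^{-2}$ on the centered cube. At bounded density, it follows that

$$
P*n+|\nabla\phi_\eta|\le C\Theta,\qquad\sum_j|\nabla\eta*V_L(x-x_j)|^2\le C\,P*n(x). \tag{A5}
$$

### 2. Removal and insertion

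**Lemma 1.** *Let $\mu_N=E(N+1,L)-E(N,L)$. Then $\mu_N\ge-C(1+N/L^d)$ for all $N$, and $\mu_N\le C(\rho_1)$ whenever $N/L^d\le\rho_1$. At fixed density, $\|\Theta\|_q\le Cq^2$ for all $q\ge1$.*

*Proof. Removal.* Let $W$ be symmetric in $x_2,\dots,x_N$. In Eq. (A1), drop the kinetic energy of particle 1 and bound the energy of the others below by $E(N-1,L)$. This gives

$$
\mathbb E\Big[W^2\Big(\sum_{j\ge2}V_L(x_1-x_j)-|h|-\mu_{N-1}\Big)\Big]\le\tfrac12\mathbb E|\nabla W|^2. \tag{A6}
$$

Taking $W=1$ and using Eq. (A4) proves the lower bound on $\mu_N$.

*Insertion.* Choose $\lambda$ and $r_0$ so small that $\eta\ge2\rho_1$ on $B(0,2r_0)$. Let $\Omega=\prod_j\vartheta(x_j)$, where $0\le\vartheta\le1$ is smooth, vanishes on $B(0,r_0)$, and equals one outside $B(0,2r_0)$. Then $1-\Omega^2\le n_\eta/(2\rho_1)$ and $|\nabla\Omega|^2\le Cn_\eta$. For nonincreasing $G\ge0$, Eq. (A2) gives

$$
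\mathbb E[\Omega^2G(\phi_\eta)]\ge\tfrac12\mathbb E\,G(\phi_\eta). \tag{A7}
$$

Let $F\ge0$ be nonincreasing and locally Lipschitz. Add to $\Omega F(\phi_\eta)\psi$ an electron in a smooth radial orbital $g$ supported in $B(0,r_0)$. The terms produced by antisymmetrization have disjoint supports, so the Rayleigh quotient is that of the product. Since $|g^2*V-\eta*V|\le C\eta$, the new electron sees a potential at most $\phi_\eta+Cn_\eta+C$. The variational principle and Eqs. (A1), (A2), and (A5) yield

$$
\mathbb E[\Omega^2F^2(\mu_N-\phi_\eta)]\le C\,\mathbb EF^2+C\,\mathbb E[F'^2\,P*n], \tag{A8}
$$

with $F$ and $F'$ evaluated at $\phi_\eta$.

Take $F(x)=(1-x)_+$. Since $\mathbb E\phi_\eta=0$, Jensen's inequality gives $\mathbb EF^2\ge1$, while $\mathbb E\,P*n=\rho$. Equations (A7) and (A8) then give $\mu_N\le C$.

*Lower tail.* It suffices to take $q\ge6$. Define the finite quantities

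$$
\theta=\|\Theta\|_q\ge1,\qquad a=\|(\phi_\eta)_-\|_q,\qquad m=\|\phi_\eta(x_1)_+\|_q .
$$

With $F(x)=x_-^{(q-1)/2}$, Eqs. (A5), (A7), (A8) and Hölder's inequality give $a^q\le Ca^{q-1}+Cq^2a^{q-3}\theta$. Hence

$$
a\le C(q^2\theta)^{1/3}. \tag{A9}
$$

*Upper tail at a particle.* For a stationary field $f$ and an even kernel $\zeta$,

$$
\rho\,\mathbb E[\zeta*f(x_1)]=\mathbb E[(\zeta*n)f]. \tag{A10}
$$

The field $\Theta$ varies by a bounded factor over unit distances, and $\xi*n\le C\Theta$. Thus $\mathbb E\,\Theta(x_1)^p\le C^{p+1}\mathbb E\,\Theta^{p+1}$.

Use Eq. (A6) with $W=\phi_\eta(x_1)_+^{(q-1)/2}$. By Eq. (A5), $|\nabla W|^2\le Cq^2\phi_\eta(x_1)_+^{q-3}\Theta(x_1)^2$. Equation (A3), Hölder's inequality, and the preceding bound with $p=2q/3$ give

$$
m^3\le Cm^2+Cq^2\theta^{2+3/q}. \tag{A11}
$$

*Upper tail at a fixed point.* For $|y-x_1|\le1$, Eq. (A3) implies

$$
\xi*\phi(y)\le C\,\eta*\phi_+(x_1)\le C\big[\phi_\eta(x_1)_++\eta*(\phi_\eta)_-(x_1)+1\big].
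$$

By Jensen's inequality and Eqs. (A10) and (A2), the middle term has norm at most $a$. The same two equations give

$$
\|(\xi*\phi)_+\|_q^q\le\mathbb E\big[\xi*(\xi*\phi)_+^q(x_1)\big]\le C^q(1+m+a)^q .
$$

Since $P\le CP*\xi$ and $|\phi|=\phi+2\phi_-$, we obtain $\theta\le C(1+m+a)$. Equations (A9) and (A11) now give $\theta\le Cq^{2/3}\theta^{2/3+1/q}$, and so $\theta\le Cq^2$. ∎

### 3. Consequences

Testing $\nu$ against $e^{ip\cdot x}\xi(x)$ shows that $\mathcal S_N$ is uniformly bounded on unit balls. Together with $\mathbb E(P*\phi)^2\le C$, this gives

$$
\int\min(|k|^{2-2d},|k|^{-4})\,\mathcal S_N(dk)\le C. \tag{A12}
$$

Part (b) follows by lower semicontinuity. In particular, $\mathcal S$ has no atom at the origin.

Summing the bounds on the chemical potential gives, for $N/L^d$ bounded and every $N'\ge0$,

$$
E(N',L)\ge E(N,L)-C|N'-N|-C(N'-N)^2/L^d. \tag{A13}
$$

It also gives $E(N,L)\le CN$. By Eq. (A4), the mean kinetic, interaction, and short-range pair energies are then all $O(N)$.

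Finally, rescale to unit density and put $r=\rho^{-1/d}$. The kinetic and interaction terms acquire factors $r^{-2}$ and $r^{-1}$. Using the ground state at one value of $r$ as a trial state at the others shows that $E/N$ is Lipschitz and semiconcave in $r$, locally uniformly and uniformly in $N$. Hence $e$ is continuous. Equation (B6) below, which does not use regularity, shows that $E/N$ converges. Thus $e$ is also semiconcave, so it has a second-order expansion almost everywhere. Almost every density is therefore regular.

## APPENDIX B: LOCAL ENERGY UNDER STRAIN

### 1. Cutting out a cube

Let $\ell\ge8$ be a power of two, $L\ge100\ell$, and $Q=[-\ell/2,\ell/2]^d$. Choose a smooth $0\le\chi\le1$ with bounded first and second derivatives. It vanishes within distance 1 of $Q^c$ and equals one at distance at least 2.

We use Fock-space localization [15]: for every fermionic state with reduced density matrices $\gamma^{(k)}$, there is a fermionic Fock-space state with reduced density matrices $\chi^{\otimes k}\gamma^{(k)}\chi^{\otimes k}$. Its positions are obtained by retaining each particle independently with probability $\chi^2(x_j)$.

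To replace the missing charge, divide the boundary layer of $Q$ into cubes of side 2. Each contains a ball of radius $1/4$ at distance at least $1/4$ from its faces and from $\operatorname{supp}\chi$. In each ball, independently, put a mixture of the vacuum and a fixed smooth Slater determinant. Choose its mean particle number to be $\rho\int(1-\chi^2)$ over that small cube.

Let $n^0$ be the resulting configuration, and $\nu^0=n^0-\rho1_Q$. The expectation $\mathbb E$ now includes this additional randomness. For a signed measure $\mu$ and $s\ge1$, define

$$
[\mu]_{z,s}=\sup\big\{|\mu(f)|:\ f\in C_c^\infty(B(z,s)),\ |\partial^af|\le s^{-|a|}\text{ for }|a|\le6\big\}.
$$

**Lemma 2.** *We have $\mathbb E[\nu]_{z,s}^2+\mathbb E[\nu^0]_{z,s}^2\le Cs^d$ and $\|[\nu]_{z,s}\|_q\le Cq^2s$.*

*Proof.* An admissible $f$ satisfies $|(-\Delta)^{(d-1)/2}f|\le CsP_s(\cdot-z)$. Since $P_s=P_{s-1}*P$, Lemma 1 gives the second assertion.

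For the first, fix $f$ and assume only the bounds on derivatives of order at most two. For $g=f$ or $g=\chi^2f$,

$$
\|\nabla g\|_{L^1}+\|\Delta g\|_{L^1}+\|\nabla g\|_{L^2}^2\le Cs^{d-1}.
$$

In two dimensions this gives $|\hat g|^2\le Cs^2\min(|k|^{-2},|k|^{-4})$. In three dimensions we use

$$
\int_{|k|=r}|\widehat{\nabla g}|^2\,d\sigma\le Cs\|\nabla g\|_{L^2}^2 .
$$

To see this, cover the sphere by six graphs of bounded slope over the coordinate planes. Apply the Cauchy–Schwarz inequality in the transverse variable and Plancherel's theorem in the other two. The angular mean of $|\hat g|^2$ is thus at most $Cs^3|k|^{-4}$. In both dimensions, Eq. (A12) gives $\mathbb E|\nu(g)|^2\le Cs^d$.

The difference $\nu^0(f)-\nu(\chi^2f)$ consists of centered retention and filling noise, of variance $O(s^d)$, and a deterministic term. The deterministic charge is neutral in each boundary cube, so that term is $O(s^{d-2})$. Hence $\mathbb E|\nu^0(f)|^2\le Cs^d$.

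To take the supremum, expand $f$ in a Fourier series on a cube of side $4s$ and multiply by a fixed cutoff at scale $s$. The coefficient of mode $j\in\mathbb Z^d$ is $O((1+|j|)^{-6})$, while the statistic of that mode has $L^2$ norm $O((1+|j|)^2s^{d/2})$. The sum converges. ∎

Write $\langle\!\langle K\rangle\!\rangle=\frac12\iint_{x\ne y}K\,d\nu\,d\nu$. Suppose that $K$ is supported in $B(z,s)\times B(z',s')$ and that $|\partial_x^a\partial_y^{a'}K|\le\kappa s^{-|a|}s'^{-|a'|}$ for $|a|,|a'|\le6$. We then say that $K$ has *size* $\kappa$. Applying $\nu$ in each variable in turn gives

$$
|\langle\!\langle K\rangle\!\rangle|\le\kappa\Big([\nu]_{z,s}[\nu]_{z',s'}+n\big(B(z,s)\cap B(z',s')\big)\Big),\qquad
\mathbb E|\langle\!\langle K\rangle\!\rangle|\le C\kappa(ss')^{d/2}. \tag{B1}
$$

Suppose instead that $K$ obeys these derivative bounds with $s'=s$, and is supported where $|x-y|\le Cs$ and $x$ lies in a ball or torus of volume $\mathcal V\ge cs^d$. A partition of unity gives

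$$
\mathbb E|\langle\!\langle K\rangle\!\rangle|\le C\kappa\mathcal V. \tag{B2}
$$

For $s=1$, the bound $|K|\le\kappa$ suffices, since local particle numbers have bounded second moments.

### 2. The tiling inequality

Let $\beta$ be smooth, radial, and nonincreasing, equal to one on $|x|\le1$ and to zero on $|x|\ge2$. Put $\beta_1=\beta$ and $\beta_s(x)=\beta(x/s)-\beta(2x/s)$ for $s=2,4,\dots$. Sums over $s$ are dyadic.

Let $A$ belong to a fixed integer basis of the symmetric matrices, and put $M_t=I+tA$ for $|t|\le t_0$, with $t_0$ small. Define

$$
U_t^s(z)=\Big\langle\!\Big\langle\frac{\xi_s(x-z)\beta_s(x-y)}{|M_t(x-y)|}\Big\rangle\!\Big\rangle
$$

and the quadratic form

$$
\mathcal E_t(\Psi)=\sum_j\int1_Q(x_j)\Big(\tfrac12|M_t^{-1}\nabla_j\Psi|^2-h\sigma_j|\Psi|^2\Big)+\Big\langle\Psi,\sum_{s\le\ell}\int_QU_t^s(z)\,dz\ \Psi\Big\rangle .
$$

Set

$$
b_1(z)=1+n(B(z,4))+\sum_{\substack{i\ne j\\x_i,x_j\in B(z,4)}}\frac1{|x_i-x_j|},\qquad
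b_s(z)=\frac{[\nu]_{z,4s}^2+n(B(z,4s))}{s^{d+1}}\quad(s\ge2).
$$

Equation (B1) and the bound on the short-range pair energy give

$$
|\partial_t^iU_t^s|\le Cb_s\quad(i=0,1,2),\qquad\mathbb Eb_s\le C/s. \tag{B3}
$$

**Lemma 3.** *There is a function $\Xi\ge0$ of the positions, independent of $t$ and $A$, with $\mathbb E\,\Xi\le C\ell^{d-1}\ln\ell$, such that every antisymmetric $\Psi\in H^1$ satisfies*

$$
\mathcal E_t(\Psi)+\langle\Psi,\Xi\Psi\rangle\ge\rho\ell^d\,e(\rho/\det M_t)\,\|\Psi\|^2. \tag{B4}
$$

*Proof.* Normalize $\Psi$. By continuity we may take $t$ rational. The torus $T'=\mathbb R^d/(L'M_t^{-1}\mathbb Z^d)$ is then tiled by $J$ translates of $Q$ whenever $L'$ is a multiple of a suitable fixed integer.

Place an independent copy of the localized and refilled state in each cube. The supports are disjoint, so this defines a fermionic state. Call its configuration $n'$, and put $\nu'=n'-\rho$. The map $x\mapsto M_tx$ turns it into a trial state for Eq. (1) on the cubic torus of side $L'$.

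Each error below is the expectation in $\Psi$ of a nonnegative function of the positions, after averaging over retention and filling. We define $\Xi$ as the sum of these functions, and bound its mean in the ground-state ensemble.

*Particle number.* Apply Eq. (A13) in every number sector, with reference number $N_0=\lfloor\rho J\ell^d\rfloor$. By the Lipschitz bounds in particle number and in scale, $\limsup E(N_0,L')/N_0=e(\rho/\det M_t)$ along the allowed $L'$. The upper limit of the trial energy per cube is therefore at least the right side of Eq. (B4), minus the expectation of

$$
C|\nu^0(Q)|+C\ell^{-d}\nu^0(Q)^2\le C\ell^{d-1}+C\ell^{-1}[\nu^0]_{0,2\ell}^2 .
$$

By Lemma 2, this error has mean $O(\ell^{d-1})$. It remains to bound the trial energy per cube from above.

*One-body terms.* Integration by parts gives

$$
\int|M_t^{-1}\nabla(\chi\Psi)|^2=\int\chi^2|M_t^{-1}\nabla\Psi|^2-\int\chi\,(\nabla\!\cdot\! M_t^{-2}\nabla\chi)|\Psi|^2 .
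$$

Thus the kinetic and Zeeman energies exceed those in $\mathcal E_t$ by at most $C\ell^{d-1}$ plus $C$ times the particle number in the boundary layer. This has mean $O(\ell^{d-1})$.

*Scales $s\le\ell$.* The periodic interaction has zero mean, so $n'$ may be replaced by $\nu'$. Consider first the part $\beta(x/\ell)/|M_tx|$, with integral $c_0>0$. Subtracting its mean contributes $-c_0[\nu'(T')^2-n'(T')]/(2|T'|)$. This is bounded above independently of $J$, and can be dropped as $J\to\infty$.

What remains per cube is $\sum_{s\le\ell}\int_QU_t^s$, evaluated on $\nu'$. If $B(z,4s)\subset\{\chi=1\}$, the expectation of $U_t^s(z)$ is the same as in $\Psi$. The other points $z\in Q$ occupy a volume $O(s\ell^{d-1})$. There we bound the original and the trial densities by their respective $Cb_s$.

A ball of radius $4s$ meets boundedly many cubes, so Lemma 2 bounds the mean of the trial $b_s$ by $C/s$. For $s=1$ we also use that the filling balls and the localized regions are mutually separated. Each scale therefore contributes a mean error $O(\ell^{d-1})$.

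*Scales $s>\ell$.* The Fourier transform of $(1-\beta(x/\ell))/|M_tx|$ is bounded by $w_\ell(k)=C|k|^{1-d}(1+\ell|k|)^{-20}$. Independence of the cubes gives

$$
\langle|\hat\nu'(k)|^2\rangle\le\big(J+J^2\,1_{\{k\in(2\pi/\ell)\mathbb Z^d\}}\big)\langle|\hat\nu^0(k)|^2\rangle ,
$$

and $|\hat\nu^0(k)|\le C(1+\ell|k|)^6[\nu^0]_{0,2\ell}$. Multiply by $w_\ell(k)/(J|T'|)$ and sum over the nonzero wavevectors of $T'$. Including the self-energy subtraction, the result is at most the expectation of $C\ell^{-1}([\nu^0]_{0,2\ell}^2+n^0(Q))$. This has mean $O(\ell^{d-1})$.

Summing the errors over the $O(\ln\ell)$ scales proves the lemma. ∎

### 3. The stress inequality

Define the excess energy as the quadratic form

$$
\mathcal D=\mathcal E_0+\Xi-\rho\ell^de(\rho)\ge0. \tag{B5}
$$

By stationarity, $\ell^{-d}\mathbb E\,\mathcal E_0(\psi)$ equals $E(N,L)/L^d$, apart from the contribution of $V_L-\beta(\cdot/\ell)V$. The dyadic pieces of this kernel have size $C/s$ with $s\ge\ell$. By Eq. (B2), they contribute $O(1/\ell)$. Hence

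$$
0\le\ell^{-d}\,\mathbb E\,\mathcal D(\psi)\le\rho\Big(\frac{E(N,L)}N-e(\rho)\Big)+C\frac{\ln\ell}\ell . \tag{B6}
$$

Letting $N\to\infty$ and then $\ell\to\infty$ shows that $E(N,L)/N$ converges.

The stress form $T_A=\partial_t\mathcal E_t|_{t=0}$ is linear in $A$. Put

$$
Y=\ell^{-d}\int_Q\Big(1+n(B(z,4))+\sum_{2\le s\le\ell}b_s(z)\Big)dz .
$$

Lemmas 1 and 2 give $\|b_s\|_q\le Cq^4/s$ for $s\ge2$, so $\|Y\|_q\le Cq^4$.

**Lemma 4.** *Let $\rho$ be regular and $\Pi=\rho^2e'(\rho)$. If $t_0$ is small enough, then for all $|t|\le t_0$, all symmetric $A$, and all antisymmetric $\Psi\in H^1$,*

$$
|t|\,\Big|T_A(\Psi)+\Pi\ell^d\operatorname{tr}A\,\|\Psi\|^2\Big|\le C|A|\Big(\mathcal D(\Psi)+t^2\ell^d\langle\Psi,Y\Psi\rangle\Big). \tag{B7}
$$

*Proof.* By linearity, take $A$ in the basis. Let $\mathcal P\ge0$ be the kinetic part of $\mathcal E_0$ plus the particle–particle part of its $s=1$ term. The second $t$-derivatives of these two terms are at most $C\mathcal P$. All other terms of $\mathcal E_t$, and their second derivatives, are bounded in absolute value by $C\ell^dY$. In particular, $\mathcal P\le\mathcal E_0+C\ell^dY\le\mathcal D+C\ell^dY$. Taylor's theorem gives

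$$
\mathcal E_t\le\mathcal E_0+tT_A+Ct^2(\mathcal D+\ell^dY).
$$

By Eq. (2), $\rho\,e(\rho/\det M_t)\ge\rho e(\rho)-t\Pi\operatorname{tr}A-Ct^2$. Insert both bounds in Eq. (B4) and use both signs of $t$. ∎

## APPENDIX C: SMALL-$k$ BEHAVIOR OF THE STRUCTURE FACTOR

### 1. Force balance

Let $u$ be a smooth gradient field on the torus. Let $\mathcal U_\varepsilon$ be the unitary that moves every particle by $x\mapsto x+\varepsilon u(x)$. The forms

$$
\mathfrak a_\varepsilon(\Phi,\Psi)=\langle\mathcal U_\varepsilon\Phi,(H-E)\mathcal U_\varepsilon\Psi\rangle
$$

are nonnegative on antisymmetric functions. They are smooth in $\varepsilon$ as bounded forms on $H^1$. Indeed, $\nabla_j$ is replaced by $(I+\varepsilon\nabla u)^{-1}[\nabla_j-\frac12\nabla\ln\det(I+\varepsilon\nabla u)]$, and all $\varepsilon$-derivatives of the pair interaction are $O(1/|x-y|)$.

Let primes denote derivatives at $\varepsilon=0$. We have $\mathfrak a_0(\cdot,\psi)=0$ and $\mathfrak a'(\psi,\psi)=0$. Divide the Cauchy–Schwarz inequality for $\mathfrak a_\varepsilon$ by $\varepsilon^2$ and use Eq. (A1). For real symmetric Lipschitz $G$, this gives

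$$
|\mathfrak a'(G\psi,\psi)|^2\le\tfrac14\langle|\nabla G|^2\rangle\,\mathfrak a''(\psi,\psi). \tag{C1}
$$

Put $K_i(x,y)=\partial_\varepsilon^iV_L\big(x-y+\varepsilon[u(x)-u(y)]\big)|_{\varepsilon=0}$ and $X=\rho\int\phi\,\nabla\!\cdot\! u$. Substituting $n=\nu+\rho$ and integrating by parts gives

$$
\mathfrak a'(\Phi,\Psi)=-\sum_j\langle\nabla_j\Phi,\nabla u(x_j)\nabla_j\Psi\rangle+\Big\langle\Phi,\Big[\tfrac14n(\Delta\nabla\!\cdot\! u)+\langle\!\langle K_1\rangle\!\rangle-X\Big]\Psi\Big\rangle. \tag{C2}
$$

In the second derivative, the term linear in $\nu$ vanishes on averaging over translations. For each orientation, that average satisfies

$$
\mathbb E\,\mathfrak a''(\psi,\psi)\le\rho^2\!\iint(\nabla\!\cdot\! u)V_L(\nabla\!\cdot\! u)+\mathbb E\langle\!\langle K_2\rangle\!\rangle+C\!\int\big(|\nabla u|^2+|\nabla^2u|^2\big). \tag{C3}
$$

### 2. Proof of part (c)

*The displacement.* Take $f=\ell^2\xi_\ell$ and $u=\ell^{-d}1_Q*\nabla f$. This field is supported in $B(0,2\ell)$, and $|\partial^au|\le C_a\ell^{1-d-|a|}$. Moreover,

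$$
\widehat{\nabla\!\cdot\! u}(k)=-\ell^2k^2\,\hat\xi(\ell k)\prod_i\frac{\sin(\ell k_i/2)}{\ell k_i/2}.
$$

Its modulus is bounded below on the shell $\Sigma_\ell=\{1/3<\ell|k|<1\}$. Therefore

$$
\mathbb EX^2\ge c\,\ell^{2d-2}\mathcal S_N(\Sigma_\ell). \tag{C4}
$$

Parseval's identity gives $\mathbb E|\nabla X|^2\le C\ell^{d-4}$. Since $|\nabla\!\cdot\! u|\le CP_\ell$, Lemma 1 gives $\|X\|_q\le Cq^2$.

*Second variation.* The first and last terms of Eq. (C3) are $O(1/\ell)$ and $O(\ell^{-d})$. Split $K_2$ dyadically in $|x-y|$.

For $2\le s\le\ell$, the piece has size $C\ell^{-2d}/s$ and contributes $C\ell^{-d}/s$, by Eq. (B2). The piece $s=1$ contributes $C\ell^{-d}$, by the bound on $b_1$. For $s>\ell$, every term has one variable in $B(0,2\ell)$, and Eq. (B1) gives $C\ell^{2-2d}s^{-3}(\ell s)^{d/2}$. Summing, we obtain

$$
\mathbb E\,\mathfrak a''(\psi,\psi)\le C/\ell. \tag{C5}
$$

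*First variation.* Let $T_A^y$ be the stress form of the cube $Q+y$, and define

$$
\mathcal T=\ell^{-d}\int T^y_{\nabla^2f(y)}\,dy .
$$

Its kinetic part is exactly the first term of Eq. (C2). Its interaction kernel is

$$
\widetilde K=\sum_{s\le\ell}\beta_s(x-y)\,\big[(\xi_s*\nabla u)(x)(x-y)\big]\cdot\nabla V(x-y).
$$

By Taylor's theorem, the piece of $K_1-\widetilde K$ at each scale $s\le\ell$ has size $C\ell^{-d-1}$. This includes the term containing $\nabla(V_L-V)=O(L^{-2})$. By Eq. (B2), each such scale contributes $O(1/\ell)$.

For $s>\ell$, Eq. (B1) gives $C\ell^{1-d}s^{-2}(\ell s)^{d/2}$, and these terms sum to $O(1/\ell)$. Finally, $\mathbb E|n(\Delta\nabla\!\cdot\! u)|\le C\ell^{-2}$. Thus

$$
\mathfrak a'=\mathcal T-X+\mathcal R,\qquad\mathbb E|\mathcal R|\le C\ell^{-1}\ln\ell, \tag{C6}
$$

where $\mathcal R$ is a multiplication operator.

*A strain depending on $X$.* Fix a smooth even real $w$ supported in $[-1,1]$, with $\int w^2=1$. For a parameter $\Lambda\ge1$, put

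$$
W_\tau=\ell^{1/4}w\big(\ell^{1/2}(X-\tau)\big),\qquad t(\tau)=\max\{-t_0,\min\{t_0,\tau/\Lambda\}\},\qquad G=\int t(\tau)W_\tau^2\,d\tau .
$$

Then $\int W_\tau^2\,d\tau=1$ and $\mathbb E\int|\nabla W_\tau|^2d\tau\le C\ell^{d-3}$. As a function of $X$, $G$ is odd, nondecreasing, 1-Lipschitz, and bounded by $t_0$.

Equations (C1) and (C5) give $\mathbb E|\mathfrak a'(G\psi,\psi)|\le C\ell^{(d-5)/2}\le C/\ell$. The product rule gives

$$
\operatorname{Re}\mathcal T(W_\tau^2\psi,\psi)=\mathcal T(W_\tau\psi)+\sum_j\langle\nabla_jW_\tau\cdot\nabla u(x_j)\nabla_jW_\tau\rangle .
$$

After integration over $\tau$, the last term has mean $O(\ell^{-3})$.

Now apply Lemma 4 in each cube $Q+y$ to the state $W_\tau\psi$, with strain $t(\tau)$. The pressure term cancels because $\int\Delta f=0$, and $\int|\nabla^2f|\le C$. The IMS formula gives

$$
\int\mathcal D(W_\tau\psi)\,d\tau\le\mathcal D(\psi)+\tfrac12\int\langle|\nabla W_\tau|^2\rangle\,d\tau .
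$$

Combining these facts with Eqs. (B6) and (C6), we find, for fixed $\ell$ and all large $N$,

$$
\mathbb E[XG]\le C\frac{\ln\ell}\ell+C\,\mathbb E\Big[\bar Y\int t(\tau)^2W_\tau^2\,d\tau\Big]. \tag{C7}
$$

Here $\bar Y$ is an average of translates of $Y$, so $\|\bar Y\|_q\le Cq^4$. The constants do not depend on $\Lambda$.

*Closing the estimate.* Let $\Lambda_0=C_0\ln^4\ell$, with $C_0$ large. Markov's inequality with $q$ proportional to $\ln\ell$ gives

$$
\mathbb E\big[\bar Y1_{\{\bar Y>\Lambda_0\}}\big]+\mathbb E\big[X^21_{\{|X|>t_0\Lambda_0/2\}}\big]\le C/\ell .
$$

For $\Lambda\ge\Lambda_0$, we have $G=X/\Lambda$ when $|X|\le t_0\Lambda_0/2$, and $XG\ge0$ always. In addition,

$$
\int t(\tau)^2W_\tau^2\,d\tau\le\min\{t_0^2,\ 2(X^2+\ell^{-1})/\Lambda^2\}.
$$

Equation (C7) therefore implies

$$
\frac{\mathbb EX^2}\Lambda\le C\frac{\ln\ell}\ell+\frac{C_1\Lambda_0}{\Lambda^2}\,\mathbb EX^2 ,
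$$

with $C_1\ge1$. Choosing $\Lambda=2C_1\Lambda_0$ gives $\mathbb EX^2\le C\ell^{-1}\ln^5\ell$.

The shell $\Sigma_\ell$ is open, so Eq. (C4) yields $\mathcal S(\Sigma_\ell)\le C\ell^{1-2d}\ln^5\ell$. These shells cover a punctured neighborhood of the origin, where $\mathcal S$ has no atom. Summing over dyadic $\ell$ proves Eq. (4). ∎

### 3. Proof of part (a)

Here we average over translations only. Fix a wavevector $0<|k|<1$ of the torus. Take $f=\sqrt2\cos(k\cdot x)$, $u=\nabla f$, and $F=\sum_jf(x_j)$. Let $m_i$ be the moments of the averaged spectral measure of $H-E$ in the vector $F\psi$. Then $m_0=NS_N(k)$, and Eq. (A1) gives $m_1=Nk^2/2$.

We have $(\mathcal U_\varepsilon\psi-\psi)/\varepsilon\to(H-E)F\psi$ in $L^2$. Lower semicontinuity of $\mathfrak a_0$ gives $m_3\le\frac12\mathbb E\,\mathfrak a''(\psi,\psi)$. In Eq. (C3), the first term equals $Nk^2\omega_p^2$ and the last is $O(Nk^4)$.

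In the middle term, translation averaging replaces $K_2$ by $2(1-\cos k\cdot r)(k\cdot\nabla)^2V_L(r)$, where $r=x-y$. The part $\beta V$ of $V_L$ contributes $O(Nk^4)$, by the bound on $b_1$.

Let $v^\sharp$ be the transform of $(1-\beta)V$, and put $g(p)=(k\cdot p)^2v^\sharp(p)$, with $g(0)=0$. The remaining kernel has Fourier coefficients $g(p+k)+g(p-k)-2g(p)$. For $p\ne0$ these are $O\big(k^4v(p)(1+|p|)^{-4}\big)$. This follows from Taylor's theorem when $|p|\ge2|k|$, and from bounding each term when $|p|<2|k|$. For $p=0$ the coefficient is $O(k^4v(k))=O(Nk^4)$.

Summing against $\rho[S_N(p)-1]/2$, with $S_N(0)$ set to zero, gives $O(Nk^4)$ by Eq. (A12). Hence $m_3\le m_1(\omega_p^2+Ck^2)$. Hölder's inequality $m_1^3\le m_0^2m_3$ now gives

$$
S_N(k)\ge\frac{k^2}{2\sqrt{\omega_p^2+Ck^2}},
$$

and part (a) follows as $N\to\infty$. ∎
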